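# Dynamic Set Cover in Optimal Worst-Case Update Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that maintains a $(1+\varepsilon)f$-approximate weighted set cover under element insertions and deletions in $O((f+\log(1/\varepsilon))/\varepsilon)$ worst-case time per update. Here $f$ is the maximum number of sets containing an element. For fixed $\varepsilon$, this is the time needed to read an insertion. Such a bound was not known even with amortization, randomization and unit costs. We also give a deterministic $O(f)$-approximation for arbitrary costs with $O(1)$ worst-case recourse and $O(f)$ amortized update time. This approximation and recourse were open even with exponential update time.

## 1. Introduction

We use hypergraph language. Sets are *vertices*, and an element is an *edge* consisting of the at most $f$ sets that contain it. There are $m$ fixed vertices with costs $c_v\in\{1,\dots,C\}$. Starting from the empty hypergraph, nonempty edges are inserted and deleted, with at most $n$ present at a time. A *cover* is a set of vertices meeting every edge, and OPT is the minimum cost of a cover. The *recourse* of an update is the number of vertices entering or leaving the maintained cover.

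For fixed $f$, the ratio $f$ is optimal under the Unique Games Conjecture [KR]. Reading an insertion takes $\Omega(f)$ time.

### Previous results

The following bounds were known for ratio $(1+\varepsilon)f$.

| Source | Update time | Guarantee |
|---|---|---|
| [BK], $f=2$, unit costs | $O(1/\varepsilon^2)$ | amortized |
| [BHN] | $O(f\log(Cn)/\varepsilon^2)$ | amortized |
| [BHNW] | $O(f^2/\varepsilon^3+f\log C/\varepsilon^2)$ | amortized |
| [AS], unit costs, ratio $f$ | $O(f^2)$ | amortized, randomized |
| [BSZ] | $O(f\log f/\varepsilon+f/\varepsilon^3+f\log C/\varepsilon^2)$ | amortized |
| [BSZ] | $O(f\log^*f/\varepsilon^2+f/\varepsilon^3+f\log C/\varepsilon^2)$ | amortized, randomized |
| [SUZ] | $O(f\log n/\varepsilon^2)$ | worst case |
| **This paper** | $O((f+\log(1/\varepsilon))/\varepsilon)$ | **worst case** |

Bukov, Solomon and Zhang [BSZ] single out update time $O(f)$ as a major open goal.

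For worst-case recourse, [BCP] treats unit costs, and the bounds in [SU] grow linearly with $C$. Recent work [BCFP, PS] handles weighted instances with ratio $O(\log n)$. Paul and Solomon [PS, §1.2] note that, for arbitrary costs, ratio $O(f)$ with constant worst-case recourse is open even with exponential update time.

### New results

**Theorem 1.** For every $\varepsilon\in(0,1/2]$, a deterministic algorithm maintains a $(1+\varepsilon)f$-approximate minimum-cost cover in $O((f+\log(1/\varepsilon))/\varepsilon)$ worst-case time per update. It also maintains a feasible fractional packing that certifies this ratio.

In particular, a $(2+\varepsilon)$-approximate weighted vertex cover and a $(2+\varepsilon)$-approximate fractional matching of a graph can be maintained in $O(\varepsilon^{-1}\log\varepsilon^{-1})$ worst-case time.

**Theorem 2.** A deterministic algorithm maintains a $20f$-approximate minimum-cost cover with $O(1)$ worst-case recourse and $O(f)$ amortized update time. The hidden constants are absolute.

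These are two variants of one algorithm. We do not obtain both worst-case guarantees simultaneously.

**Model.** We use a word RAM with multiplication and division and word size $w=\Omega(\log(mnC/\varepsilon))$. For fixed $\varepsilon$, space and initialization time are $O(m\log(2Cn)+fn)$. The cover in Theorem 1 supports membership and total-cost queries in $O(1)$ time and can be listed with $O(1)$ delay. As in [SUZ], an update may switch to a substantially different cover prepared in the background.

### The idea

Bhattacharya and Kulkarni [BK] analyze dynamic vertex cover using the load a vertex would have if its edge weights were truncated at $t$. Their key idea is that a disturbance at weight $t$ propagates only toward larger weights, where repairs are cheaper. They also show that an insertion moves the critical truncation point by only a constant factor. In hypergraphs, each repair can disturb $f$ vertices, which leads to the $f^2$ bound in [BHNW].

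We make the critical truncation point part of the algorithm and call it the vertex's *price*. An insertion lowers prices but changes no old edge weight. The new edge receives a weight so small that one rebuild of the edges at least as heavy accounts for it permanently. Each update therefore pays for just one rebuild.

We also use lazy rebuilding of a prefix of the weight hierarchy [BHN], dead weight [BHNW], background rebuilding [BHNW, SUZ], and rate-monotonic scheduling [LL]. Gradual switching between covers appears in [BCP, SU]. Giving priority to repairs at large weights appears in [BCFP, PS].

## 2. The basic structure

Fix a power of two $K\ge512$ and a parameter $\lambda\in\{0,1/2\}$. Theorem 1 uses $\lambda=0$ and Theorem 2 uses $\lambda=1/2$. Put
$$\delta=96/K<1/4,\qquad U=K(f+\log K).$$

Multiply all costs by $Kn$. The *grid* consists of the numbers $a2^b\le 2c_{\max}$ with integers $K\le a<2K$ and $b\ge0$. It has $O(K\log(2Cn))$ values. Each grid value $t\le c_{\max}$ has a successor $t^+\le(1+1/K)t$.

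A *state* consists of the following.

- Each edge $e$ has a grid *weight* $y_e\le c_{\max}$ and an assigned vertex $a(e)\in e$. It may be flagged *fresh*.
- Each vertex $v$ has a *price* $p_v$, which is a grid value or $\infty$. Initially all prices are $\infty$.
- There is a collection of *marks*. Each mark sits at a vertex and has a grid weight.

Define the truncated load
$$W_v(t)=\sum_{e\ni v}\min(y_e,t).$$
Let $W_v^*(t)$ be the same sum with the fresh edges of weight less than $t$ omitted. Let $M_v(t)$ be the total weight of those marks at $v$ whose weight is at most $t$.

We maintain five invariants.

- **(I1)** $p_{a(e)}\le y_e$ for every edge $e$.
- **(I2)** $W_v(p_v)\le c_v$ for every vertex $v$.
- **(I3)** If $p_v<\infty$, then $c_v\le(1+1/K)(W_v(p_v)+M_v(p_v))$.
- **(I4)** If $e$ is fresh, $v\in e$ and $t\le y_e$, then $W_v^*(t)\le c_v$.
- **(I5)** The non-fresh edges at $v$ have total weight at most $c_v/(1-\lambda)$.

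By (I1), the vertices of finite price form a cover.

### 2.1 Operations

**Insert($e$).** For each $v\in e$, before adding $e$, find the largest grid value $q_v\le p_v$ such that
$$W_v(q_v)+q_v\le c_v.$$
It exists because the smallest grid value is $K$ and $c_v\ge Kn$. Set $p_v=q_v$ and put a mark of weight $q_v$ at $v$.

Add $e$ as a fresh edge with $y_e=\min_{v\in e}q_v$, and let $a(e)$ attain this minimum. Put $f$ additional marks of weight $y_e$ at $a(e)$.

**Delete($e$).** Remove $e$. At each $v\in e$ of finite price, put a mark of weight $p_v$.

**Rebuild($r$).** Let $N(t)$ denote the number of edges of weight at least $t$. Let $\theta$ be the smallest grid value with $N(\theta)\le r$, and let $H=\{e:y_e\ge\theta\}$.

Erase all marks of weight at least $\theta$. *Reset* to $\infty$ the price of every vertex that has $p_v\ge\theta$ and either belongs to an edge of $H$ or carried an erased mark. Give each $e\in H$ the lower bound
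$$g_e=\begin{cases}\theta&\text{if $e$ is fresh},\\ \max(\theta,\lambda y_e)&\text{otherwise}.\end{cases}$$
This is a grid value. Then declare all edges of $H$ non-fresh and *growing*.

Write $u_v$ for the number of growing edges at $v$, and $b_v$ for the total weight of its other edges. For $t=\theta,\theta^+,\dots$, while growing edges remain, perform this round:

1. Every reset vertex with $p_v=\infty$ and $b_v+u_vt^+>c_v$ receives price $t$.
2. Every growing edge $e$ with $g_e\le t$ and a vertex of finite price stops growing. Set $y_e=t$ and let $a(e)$ be such a vertex.

**Lemma 3.** The operations are well defined and preserve (I1)–(I5).

*Proof.* **Insertion.** Prices only decrease, so (I1) holds. The choice of $q_v$ gives (I2). If $p_v$ is unchanged, (I3) persists. Otherwise maximality of $q_v$ gives, in terms of the old loads,
$$c_v<W_v(q_v^+)+q_v^+\le(1+1/K)(W_v(q_v)+q_v),$$
and the new mark supplies the term $q_v$.

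For $v\in e$ and $t\le y_e$, the new $W_v^*(t)$ is at most the new $W_v(p_v)$, hence at most $c_v$. For $t>y_e$, it is unchanged. This proves (I4). Invariant (I5) is unaffected.

**Deletion.** Only (I3) could fail. The load $W_v(p_v)$ drops by at most $p_v$, and the new mark compensates for this.

**Rebuild.** At the start of round $t$, each reset vertex still of infinite price satisfies
$$b_v+u_vt\le c_v.\tag{1}$$
For $t=\theta$, the left side is the old $W_v(\theta)$, so (1) follows from (I2). Step 1 ensures (1) for the next round, and step 2 only helps.

An edge still growing at the start of round $t$ either has $g_e\ge t$ or has only vertices of infinite price. In both cases $t\le c_{\max}$, so the process ends within the grid.

Step 2 gives (I1) for edges of $H$. If $e\notin H$, then $p_{a(e)}\le y_e<\theta$, so $a(e)$ is not reset.

Suppose a reset vertex receives price $t$. Its final $W_v(t)$ equals $b_v+u_vt$ at that moment. Thus (1) gives (I2), and the condition in step 1 gives (I3). If its price stays infinite, (1) gives (I2). For a vertex that is not reset, $W_v(p_v)$ and $M_v(p_v)$ are unchanged.

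Edges that remain fresh have weight below $\theta$. For $t\le\theta$, every edge of $H$ at $v$ contributes $t$ to $W_v^*(t)$ both before and after the rebuild. This proves (I4).

For (I5), consider a vertex $v$ meeting $H$.

- *Suppose $v$ is reset.* An edge at $v$ can finish above the new $p_v$ only if it was non-fresh and its new weight is $\lambda$ times its old weight. The new load is therefore at most $W_v(p_v)+\lambda c_v/(1-\lambda)\le c_v/(1-\lambda)$.
- *Suppose $v$ is not reset.* Then $p_v<\theta$, so each edge of $H$ at $v$ finishes at $g_e$. If none of them was fresh, the non-fresh load does not increase. Otherwise (I4) gave $W_v^*(\theta)\le c_v$. The new non-fresh load is at most $W_v^*(\theta)+\lambda c_v/(1-\lambda)\le c_v/(1-\lambda)$. ∎

### 2.2 Ranks and approximation

An *item* is an edge or a mark. The *rank* of an item of weight $t$ is $N(t)$. We count marks in *units* of $2f$ marks, allowing fractional units. Let $D(r)$ be the number of units of marks of rank at most $r$.

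The following facts are immediate from the definitions.

- **(R1)** An insertion or deletion creates at most one unit of marks. It changes no existing weight and changes the rank of each surviving item by at most one.
- **(R2)** Rebuild($r$) *touches* (reweights or erases) exactly the items of rank at most $r$. At most $r$ of these are edges. Every other item keeps its weight and rank.

Call a state *clean* if $D(r)\le48r/K$ for all $r\ge0$. Let $Y$ be the total weight of the edges and $M$ the total weight of the marks.

**Lemma 4.** In a clean state, at most $\delta N(t)$ fresh edges have weight at least $t$. Moreover,
$$M\le\delta fY,\qquad (1-\lambda)(1-\delta)Y\le\mathrm{OPT},$$
and the vertices of finite price cost at most $(1+1/K)(1+\delta)fY$.

*Proof.* At most $2fD(N(t))\le\delta fN(t)$ marks have weight at least $t$. Each fresh edge still has its $f$ additional marks, because a rebuild erasing them would make it non-fresh. This proves the first claim.

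Integrating over $t$ shows that $M\le\delta fY$ and that fresh edges have total weight at most $\delta Y$. By (I5), the values $(1-\lambda)y_e$ on non-fresh edges form a feasible packing: their sum at each $v$ is at most $c_v$. Weak duality gives the bound on OPT. Finally, summing (I3) bounds the cost by $(1+1/K)(fY+M)$. ∎

Take $\lambda=0$ and let $K$ be the least power of two that is at least $400/\varepsilon$. A clean state then has approximation ratio at most
$$\frac{(1+1/K)(1+\delta)}{1-\delta}f\le(1+\varepsilon)f.\tag{2}$$

### 2.3 Implementation

We use one data structure from the literature [B+, §3], which builds on [PD]. It maintains $O(w/\log w)$ nonnegative word-size integers in linear space. It supports $\pm1$ changes, prefix sums, and finding the first prefix whose sum reaches a given value, each in $O(1)$ worst-case time.

The grid has $O(Kw)$ values. A fixed tree of these structures therefore supports the same operations on a grid-indexed array in $O(\log K)$ worst-case time.

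**Lemma 5.** An insertion, a deletion, or an evaluation of $D(r)$ takes $O(U)$ time. Rebuild($r$) takes $O(U(1+r/K+D(r)))$ time.

*Proof.* For each grid value, store lists of the edges and marks of that weight. Maintain prefix sums of the two list sizes in decreasing weight order. A search followed by a prefix sum finds $\theta$ and $D(r)$.

For each vertex, store $W_v(p_v)$, the number of its edges of weight at least $p_v$, and its number of edges of each weight. Each grid-indexed array has a bitmap of its nonzero entries, occupying $O(K)$ words. Finding an extreme set bit of a word takes constant time [FW], and hence so does rounding down to the grid. We also keep the vertices of finite price in a linked list, with their total cost.

To compute $q_v$, let $z$ be the smaller of $p_v$ and the largest edge weight at $v$. Take $z=0$ if $v$ has no edges. The function $W_v$ is constant on $[z,p_v]$. If $W_v(p_v)+z\le c_v$, then $q_v$ is $\min(p_v,c_v-W_v(p_v))$ rounded down.

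Otherwise, walk down the grid from $z$, updating $W_v(t)$ in constant time per value using the counts. Some edge at $v$ has weight at least $z$. As in [BK], every $t\le z/2$ therefore satisfies
$$W_v(t)+t\le W_v(z)-(z-t)+t\le c_v.$$
So the walk has at most $K$ steps. Including the prefix-sum changes, insertions and deletions take $O(fK)$ time.

In a rebuild, enumerate $H$ in decreasing weight order, and enumerate the marks to erase. Build the incidence lists of $H$. For a reset vertex, the initial $b_v$ is computed from the old values as
$$W_v(p_v)-\sum_{e\in H,\ e\ni v}\min(y_e,p_v).$$

Keep each vertex of infinite price with $u_v>0$ in a bucket indexed by $(c_v-b_v)/u_v$ rounded down. Step 1 of round $t$ prices exactly the vertices in bucket $t$. When an edge first has a vertex of finite price $p$, schedule it to stop in round $\max(p,g_e)$.

Stopping an edge changes at most $f$ bucket assignments, always to buckets beyond the current round. One forward scan of a bitmap skips all idle rounds. The stored vertex data are then updated from the incidence lists. The total time is
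$$O\bigl(K+(f+\log K)|H|+fD(r)\log K\bigr),$$
which is within the claimed bound. ∎

## 3. The amortized algorithm

Let $r_j=K2^j$, and let $I\ge1$ be minimal with $r_I\ge2n$. For each *class* $j\in\{1,\dots,I\}$, *band $j$* consists of the marks with rank in $(r_j/4,r_j]$. The band is *overloaded* if it contains at least $6\cdot2^j$ units.

There are two ways to process update number $\tau$.

- A **light step** applies the update and calls Rebuild($r_0$).
- A **full step** applies the update and calls Rebuild($r_i$). Here $i$ is the largest class such that $2^i$ divides $\tau$ and band $i$ is overloaded. If there is no such class, $i=0$.

After either step, no mark has rank at most $K$. After a full step, no band $j$ with $2^j\mid\tau$ is overloaded.

The *history* of a state is the sequence of states through which the operations produced it from the empty state.

**Lemma 6.** Consider a state after $\tau$ updates with no mark of rank at most $K$. Suppose that for each class $j$, its history contains a state after at least $\tau-2^{j+1}$ updates in which band $j$ was not overloaded. Then the state is clean.

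*Proof.* Consider the marks now of rank in $(r_j/3,2r_j/3]$. At most $2^{j+1}$ units of them were created since that earlier state. The others were then in band $j$, by (R1), (R2) and $2^{j+1}\le r_j/12$. So there are at most $8\cdot2^j$ units.

These intervals cover all ranks in $(K,n]$. Hence
$$D(r)\le\sum_{j:\,r_j<3r}8\cdot2^j\le48r/K.\qquad∎$$

**Lemma 7.** Start from a clean state and perform at most $x$ consecutive full steps. Suppose every power of two dividing one of their update numbers is at most $x$. Then the steps take $O(xU)$ time, and their rebuild parameters sum to at most $18Kx$.

*Proof.* Every rebuild parameter is at most $Kx$. An erased mark was therefore either created during these steps or initially had rank at most $Kx+x\le2Kx$. So at most $x+96x=97x$ units are erased.

A rebuild with $i\ge1$ erases at least $6r_i/K$ units. The parameters thus sum to at most $Kx+97Kx/6\le18Kx$. The number of band tests is at most $\sum_{2^j\le x}(x/2^j+1)=O(x)$. Now apply Lemma 5. ∎

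The *amortized algorithm* uses a full step for every update. It is clean after every step by Lemma 6. By Lemma 7, its first $x$ updates take $O(xU)$ time. Together with (2), this proves the amortized version of Theorem 1.

## 4. Worst-case update time

We maintain a *foreground* state, which supplies the output. Background jobs can *fork*, obtaining a private copy of the foreground, and later *commit*, replacing the entire foreground by their copy. Section 4.1 implements both operations in constant time.

Step $\tau$ has three parts.

1. Perform a light step on the foreground, and record the update in a buffer holding the last $2^I$ updates.
2. For each class $j$ with $2^j\mid\tau$, release a job $(j,\tau)$. Its *window* consists of steps $\tau,\dots,\tau+2^j-1$.
3. Work on jobs for $SU$ time, or until none remains, always running the unfinished job of smallest class. Here $S$ is a sufficiently large absolute constant.

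A bitmask of unfinished classes allows release and selection in constant time.

When a job of class $j$ first runs, it tests whether band $j$ is overloaded in the foreground. If not, it finishes. Otherwise it does the following.

- It forks and calls Rebuild($r_j$) on its copy.
- It replays the updates that its copy is missing, in order, using full steps.
- When no update is missing, it commits.
- It frees its records, as described below, and finishes.

The test and fork form one atomic action. So do the final check for missing updates and the commit. All other work can be interrupted after a constant number of instructions.

A job is *open* between its fork and its commit. A job that interrupts another finishes before the other resumes. Thus the open jobs form a stack with decreasing classes, and only the innermost one can access its copy. While a job is open, the foreground's history passes through the state at which that job forked.

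### 4.1 Forks and commits

The state, including scratch space, is stored in an array of cells. Edge identifiers and the update buffer are kept outside this array.

Each cell has a base value and a stack of *records*. A record belongs to a job. It has a *public* value, a *private* value, and a bit saying whether the job has written the private value. The cell's *public value* is that of its top record, or the base value if it has no record. A new record starts with both values equal to the cell's public value.

Each job keeps a doubly linked list of its records. Its *parent* is the innermost job that was open when it forked, if any. Forking pushes the job onto the stack of open jobs. Committing pops it and sets a flag.

To *retire* a record of a committed job, pop it from its cell. If its bit is set, copy its private value to the public value of the parent's record in that cell, creating that record if needed. If there is no parent, copy it to the base value.

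Every access to a cell first retires the top record if its job has committed. Let $J$ be the innermost open job. If there is none, the access uses the base value. Otherwise:

- A write first creates a record for $J$ if needed. The foreground writes its public value, and $J$ writes its private value.
- The foreground reads the cell's public value. Job $J$ reads its private value if it has a record, and otherwise the cell's public value.

After committing, a job retires all its remaining records before it finishes.

**Lemma 8.** This implements forks, commits and memory accesses in $O(1)$ time each. Each write causes at most two records to be created in total.

*Proof.* When $J$ commits, all jobs that forked later have finished, so its records are on top. No record is pushed over them before they are retired. Hence only a top record can belong to a committed job, and each access retires at most one record.

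While $J$ is open, a foreground change is stored in a record of $J$ or of a later job. The values beneath those records remain the values at its fork, with any retirement pending from before the fork applied first. So $J$ sees exactly its fork state together with its own writes.

Retiring its records discards their public values and installs exactly those writes. Since every access first performs any pending retirement, the commit takes effect immediately.

A write creates at most one record. Retiring a privately written record creates at most one more, whose bit is unset. ∎

### 4.2 Analysis

We consider the execution up to the first step, if any, at whose end a job's window closes with the job unfinished.

**Lemma 9.** The foreground is clean after part 1 and throughout part 3 of each of these steps.

*Proof.* Call a state *$(j,a)$-certified* if its history contains a state after at least $a$ updates in which band $j$ is not overloaded. The foreground is $(j,a)$-certified when job $(j,a)$ commits or finds its band not overloaded. Call this moment the job's *decision*.

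We claim that the foreground stays certified. Only a commit by another job $J$ could destroy the property. If $J$ forked after the decision, it inherits the property by induction. Otherwise $J$ was open at the decision and has class greater than $j$. If it forked after update $a$, its first rebuild empties band $j$. If it forked before update $a$, it replays that update with a full step, after which band $j$ is not overloaded. This proves the claim.

At step $\tau$, take $a=2^j(\lfloor\tau/2^j\rfloor-1)>\tau-2^{j+1}$. Either job $(j,a)$ has finished, or $a\le0$ and the empty state is a certificate. Also, the foreground has no mark of rank at most $K$. Lemma 6 applies. ∎

In particular, each light step erases at most $1+48(K+1)/K=O(1)$ units and takes $O(U)$ time.

**Lemma 10.** If $S$ is a sufficiently large constant, every job finishes within its window.

*Proof.* Suppose $(i,a)$ is a first job to fail. Throughout its window, the scheduler spends its full budget on jobs of class at most $i$. All these jobs were released within this window, since earlier ones met their deadlines.

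Let $\mathcal J$ be the set of jobs that fork during the window, and put
$$Z=\sum_{J\in\mathcal J}2^{\mathrm{class}(J)}.$$
We show that $Z=O(2^i)$.

Regard a mark as keeping its identity when a state is copied. Marks created by replaying an update are new marks. A job in $\mathcal J$ *owns* the marks in its band at its test. A job of class $j$ thus owns at least $6\cdot2^j$ units.

*Once an owner $J$ of a mark $\mu$ commits, $\mu$ does not reappear in the foreground during the window.* Let $j$ be the class of $J$. Its first rebuild erased $\mu$ from its copy. Any other job of $\mathcal J$ open at this commit has class $h>j$ and forked fewer than $2^h$ updates before the test of $J$. If $\mu$ existed at that fork, its rank was at most $r_j+2^h\le r_h$. So that job also erases $\mu$ before committing. Jobs that fork later copy states without $\mu$.

*Every mark has at most three owners.* Let its first owner $J$ have class $j$. By the preceding paragraph, every other owner performs its test while $J$ is open, and so has smaller class. At that test the mark's rank exceeds $r_j/4-2^j\ge r_j/8$. The other owner's class is therefore $j-1$ or $j-2$. Two owners cannot have the same class, since the first would commit before the second is tested.

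Owned marks have three possible origins.

- They were in the foreground after the light step for update $a$. Their rank was then at most $r_i+2^i\le2r_i$. By Lemma 9, there are at most $96\cdot2^i$ such units.
- They were created by later light steps in the window. This gives at most $2^i$ units.
- They were created by replays. A job of class $j$ replays fewer than $2^j$ updates, so this gives at most $Z$ units.

Consequently $6Z\le3(97\cdot2^i+Z)$, and $Z\le97\cdot2^i$.

A job of class $j$ forks from a clean state. Its first rebuild takes $O(2^jU)$ time and leaves its copy clean. None of its replayed update numbers is divisible by $2^j$. Lemma 7 with $x=2^j$ therefore bounds its replay time by $O(2^jU)$.

The window contains $O(2^i)$ initial tests and light steps. By Lemma 8, the cost of freeing records is proportional to the number of writes already counted. So the total job work in the window is at most $c\,2^iU$, where $c$ is independent of $S$. Taking $S>c$ gives a contradiction. ∎

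**Proof of Theorem 1.** Choose $\lambda$ and $K$ as in (2). By Lemmas 9 and 10, the foreground is clean after every update. Each update takes $O(U)=O((f+\log(1/\varepsilon))/\varepsilon)$ time. Output the vertices of finite price. By Lemma 4 and its proof, the non-fresh edge weights form a feasible packing that certifies the ratio (2). ∎

## 5. Constant worst-case recourse

Run the amortized algorithm with $\lambda=1/2$ and $K=2048$. A rebuild now leaves every non-fresh edge with at least half its weight.

Each edge has an *output vertex* $o(e)\in e$. We output
$$X=\{o(e):e\text{ is present}\},$$
maintained with a counter at each vertex. To *synchronize* $e$ is to set $o(e)=a(e)$.

We keep a stack of edges awaiting synchronization. After full step $\tau$, do the following.

1. If the update inserted an edge, synchronize it.
2. Push the other edges of the rebuilt set $H$ onto the stack, sorted by their weights before the rebuild, with the heaviest on top. Call these entries *batch $\tau$*.
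3. Pop $26K$ entries, or all entries if there are fewer. Synchronize each popped edge that is still present.

The set $X$ is always a cover, the recourse is at most $52K+1$, and the amortized time is $O(f)$. It remains to bound the cost.

Fix the end of a step $T$. Below, $N$, $Y$ and $M$ refer to the state at this time. Call a batch *pending* if it still has an entry on the stack. For a pending batch $\tau$, define:

- its age $x=T-\tau+1$;
- the parameter $r=r_i$ of its rebuild;
- the clean state $\sigma$ at the end of step $\tau-1$, with edge counts $N_\sigma$.

**Lemma 11.** A pending batch has had at least $8Kx$ entries popped, and $8Kx<r$. Every later rebuild up to step $T$ has parameter at most $Kx$. In particular, the intervals $(2Kx,r]$ of different pending batches are disjoint.

*Proof.* Let $x'=\min(x,2^i)$. Since $2^i\mid\tau$, every power of two dividing one of $\tau+1,\dots,\tau+x'-1$ is at most $x'$. By Lemma 7, these steps push at most $18Kx'$ entries.

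Because the batch is pending, steps $\tau,\dots,\tau+x'-1$ pop $26Kx'$ entries, all from this batch or later ones. At least $8Kx'$ come from this batch. Hence $8Kx'<r=K2^i$, which forces $x'=x$.

The bound on later parameters follows from the divisibility observation. The interval of a later pending batch thus ends at or below $Kx$, which proves disjointness. ∎

For a pending batch, let $t_0$ be the $(8Kx)$-th largest edge weight in $\sigma$. All its remaining entries had weight at most $t_0$ in $\sigma$. Define
$$B_\tau=\int_0^{t_0}\min(N_\sigma(t),2r)\,dt.$$

**Lemma 12.** The sum of $B_\tau$ over all pending batches is at most $8Y$.

*Proof.* Fix a pending batch and $0<t\le t_0$. Consider the $s=N_\sigma(t)\ge8Kx$ edges of weight at least $t$ in $\sigma$.

By Lemma 4, at most $s/4$ of them are fresh in $\sigma$. At most $x$ are deleted by time $T$. At most $(K+1)x$ are touched by rebuilds after step $\tau$, since such edges have rank at most $Kx+x$ at the end of step $\tau$.

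Since $(K+2)x\le s/4$, at least $s/2$ edges fall into none of these groups. Each of them now has weight at least $t/2$. Therefore
$$N(t/2)\ge N_\sigma(t)/2\ge4Kx.$$
Also $r\ge4Kx$, so
$$\min(N_\sigma(t),2r)\le2\min(N(t/2),r)\le4\bigl(\min(N(t/2),r)-2Kx\bigr).$$

The last expression is four times the length of $(0,N(t/2)]\cap(2Kx,r]$. By Lemma 11, the integrands at any given $t$ sum to at most $4N(t/2)$ over all pending batches. Finally, $\int_0^\infty4N(t/2)\,dt=8Y$. ∎

**Proof of Theorem 2.** Let $\Lambda_v$ be the total current weight of the edges and marks at $v$. By Lemma 4,
$$\sum_v\Lambda_v\le fY+M\le(1+\delta)fY.$$

For each $v\in X$, choose one edge $e$ with $o(e)=v$. If no rebuild has touched $e$ since its last synchronization, then $v=a(e)$. In that case (I1) and (I3) give $c_v\le(1+1/K)\Lambda_v$.

Otherwise, let $\tau$ be the first step whose rebuild touched $e$ after its last synchronization. Its entry in batch $\tau$ is still on the stack. In the corresponding state $\sigma$, we had $v=a(e)$ and $p_v\le y_e\le t_0$. By (I3), $c_v/(1+1/K)$ is at most the total weight of the items at $v$ in $\sigma$, each truncated at $t_0$.

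Call an item of $\sigma$ *changed* if it has since been deleted or touched by a rebuild. Unchanged items contribute at most $\Lambda_v$.

Apart from at most $x$ deleted edges, every changed item had rank at most $r+x\le2r$ in $\sigma$. For $0<t\le t_0$, put $h(t)=\min(N_\sigma(t),2r)$, so that $h(t)\ge8Kx$. Among the changed items of weight at least $t$ in $\sigma$, there are at most
$$h(t)+x\le\left(1+\frac1{8K}\right)h(t)$$
edges. By cleanliness, there are at most $\delta f h(t)$ marks.

An edge belongs to at most $f$ vertices and a mark to one. Integrating over $t$, the changed items for batch $\tau$ contribute at most $(1+\delta+1/(8K))fB_\tau$ over all vertices together.

By Lemma 12 and the bound $Y\le2\,\mathrm{OPT}/(1-\delta)$ from Lemma 4,
$$c(X)\le\left(1+\frac1K\right)\left(9(1+\delta)+\frac1K\right)\frac{2f}{1-\delta}\,\mathrm{OPT}\le20f\cdot\mathrm{OPT},$$
where the last inequality uses $K=2048$ and $\delta=3/64$. ∎
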